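\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\W}{\mathcal W}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}

\title{Singularities at Infinity of $k$-Hessian Equations\\ in the Critical Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study entire admissible solutions of finite mass to the Liouville equation
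$F_k[u]=e^{-u}$ in the critical dimension $n=2k$. For $n=2$ they are the standard
bubbles, by the theorem of Chen and Li. In higher dimensions the same was known for
solutions that tend to $+\infty$ at infinity. We prove that the Chen--Li theorem is
false in every even dimension $n\ge12$: there are smooth solutions of arbitrarily
small mass that stay bounded along a minimal cone of dimension $k+1$. In the positive
direction, we prove in all even dimensions $n\ge4$ that a solution of finite mass is a
bubble if it grows at most like $|x|^d$ with $d<2n/(n-2)$. The counterexamples can be
chosen with $d\le2+Cn^{-1/2}$, so $2$ is the optimal growth exponent independent of
the dimension. The proofs use a new homogeneous $k$-harmonic function, a subsolution
adapted to the cone, and a covering estimate for contact sets.
\end{abstract}

\section{Introduction}

The subject of this paper is the $k$-Hessian Liouville equation
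\begin{equation}\label{eq:L}
 F_k[u]=e^{-u}\quad\text{in }\R^n,\qquad \int_{\R^n}e^{-u}\,dx<\infty ,
\end{equation}
in the critical dimension. Thus $n=2k$ everywhere below. The integral in
\eqref{eq:L} is called the mass of $u$. The equation and the mass are invariant under
translations and under $u\mapsto u(\lambda x)-n\log\lambda$. There is an explicit
family of solutions, the \emph{bubbles}
\begin{equation}\label{eq:bubble}
 u(x)=(k+1)\log\bigl(1+\lambda|x-x_0|^2\bigr)
 -\log\Bigl(2^k(k+1)^k\tbinom{2k}{k}\lambda^k\Bigr),\qquad\lambda>0 .
\end{equation}
We ask whether there are others. This amounts to asking whether the singularity of a
solution at infinity has to be logarithmic.

For a symmetric matrix $A$, let $\sigma_j(A)$ be the $j$-th elementary symmetric
function of its eigenvalues, and put
\[
 F_k[u]=\sigma_k(D^2u),\qquad
 \Gamma_k=\{A:\ \sigma_1(A)>0,\dots,\sigma_k(A)>0\}.
\]
A $C^2$ function is \emph{admissible} if its Hessian lies in $\Gamma_k$. Solutions of
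\eqref{eq:L} are always assumed admissible, and they are then smooth by elliptic
regularity. A continuous function is \emph{$k$-convex} if every $C^2$ function
touching it from above has Hessian in $\overline\Gamma_k$ at the contact point. It is
\emph{$k$-harmonic} if, in addition, no admissible function touches it from below.
This is equivalent to the vanishing of its Hessian measure \cite[Section~2]{TW}.

When $k=1$, the function $v=-u$ solves $-\Delta v=e^v$ in the plane. Chen and Li
\cite{CL} proved that every solution of finite mass is a bubble. Their theorem and the
estimates of Brezis and Merle \cite{BM} underlie the blow-up analysis of this equation,
including the mass quantization of Li and Shafrir \cite{LS}. The Kelvin transform
exchanges infinity with a finite point, where isolated singularities of finite mass
are logarithmic \cite{ChouWan}. Esposito \cite{Esp} extended the Chen--Li theorem to
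the $n$-Laplacian in all dimensions, again with no condition at infinity. For the
fourth order Liouville equation, which has no maximum principle, other solutions do
exist \cite{CC}.

For Hessian equations, the potential theory of Trudinger--Wang \cite{TW}, Labutin
\cite{Lab} and Phuc--Verbitsky \cite{PV} controls $k$-convex functions that are bounded
from above. Using it, Ma and Zang \cite{MZ} showed that a nonpositive solution of
$F_k[u]=e^{-u}$ in a punctured ball is asymptotic to a multiple of $\log|x|$ at the
puncture. They also showed that nonpositive $k$-harmonic functions on
$\R^n\setminus\{0\}$ are constant when $n=2k$. On the global problem, the strongest
result we know is due to Dai, Fu, Gui and Qin \cite[Theorem~1.8]{DFGQ}: for $k\ge2$, a
solution of \eqref{eq:L} is a bubble provided that
\begin{equation}\label{eq:proper}
 u(x)\to+\infty\qquad\text{as }|x|\to\infty .
\end{equation}

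When $k\ge2$, two things separate the point at infinity from a finite point. There is
no Kelvin transform. Moreover, near infinity the natural bound for $u$ is a bound from
below, and nonnegative $k$-harmonic functions satisfy no Harnack inequality, as $|x_1|$
shows. Convex examples such as $|x_1|$ have sublevel sets of infinite volume, so one
might still expect finite mass to imply \eqref{eq:proper}. We show that it does not,
and that the obstruction comes from curved minimal cones.

To state the results, identify $\R^n$ with the space of real $k\times2$ matrices and let
\[
 \C=\{x\in\R^n:\ \operatorname{rank}x\le1\}.
\]
This is a minimal cone of dimension $k+1$, smooth away from the origin. It belongs to
the family studied by Kerckhove and Lawlor \cite{KL}. We write $f\asymp g$ when $f/g$
lies between two positive constants. The first theorem shows that, for nonnegative
$k$-harmonic functions, nothing like the B\^ocher theorem of \cite{MZ} holds.

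\begin{theorem}\label{thm:H}
Let $n=2k\ge12$. There are exponents $d>2$ and $1<\alpha<d/2$ and a $k$-harmonic
function $H\in C^1(\R^n)$, homogeneous of degree $d$, such that
\[
 H(x)\asymp\dist(x,\C)^\alpha|x|^{d-\alpha}
 \qquad\text{and}\qquad |\{H<1\}|<\infty .
\]
One can take $d\le2+C_0n^{-1/2}$, where $C_0$ is an absolute constant.
\end{theorem}

Our main theorem produces solutions of \eqref{eq:L} that behave like $H$ at infinity.

\begin{theorem}\label{thm:main}
Let $n=2k\ge12$ and let $H$ be as in Theorem~\ref{thm:H}. For every sufficiently large
$K$ there is an admissible solution $u_K\in C^\infty(\R^n)$ of \eqref{eq:L} with
\[
 KH-1\le u_K<KH\quad\text{in }\R^n,\qquad
 \lim_{|x|\to\infty}(u_K-KH)=0 .
\]
Its mass is comparable to $K^{-n/d}$. In particular $u_K$ is not a bubble, and
\eqref{eq:L} has solutions of arbitrarily small mass.
\end{theorem}

Hence \eqref{eq:proper} cannot be removed from the theorem of \cite{DFGQ}, and the mass
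is not quantized. The Brezis--Merle theory fails too: blow-up needs no minimal amount
of mass and need not occur at isolated points.

\begin{corollary}\label{cor:BM}
Let $n=2k\ge12$. There is a sequence of solutions of \eqref{eq:L}, with masses tending
to zero, that tends to $-\infty$ uniformly on $\C$ and to $+\infty$ locally uniformly
in $\R^n\setminus\C$.
\end{corollary}

Finally, we prove that this phenomenon requires fast growth. No lower bound for $u$ is
assumed.

\begin{theorem}\label{thm:class}
Let $n=2k\ge4$ and let $u$ be an admissible solution of \eqref{eq:L}. If
\[
 u(x)\le C(1+|x|)^d\qquad\text{for some }d<\frac{2n}{n-2},
\]
then $u$ is a bubble.
\end{theorem}

Thus at most quadratic growth gives the classification in every dimension, while for
each $d>2$ the bound $O(|x|^d)$ fails to give it in all large even dimensions. Two
questions are not settled here. We do not know whether the growth condition can be
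dropped when $4\le n\le10$, and we do not know the exact threshold exponent for a fixed
$n\ge12$. For the cone $\C$ itself the restriction $n\ge12$ is forced; see
Remark~\ref{rem:12}.

The mechanism is the following. Far from the origin, $\{H<1\}$ is a thin tube around
$\C$. In the tube, $D^2H$ has $k-1$ large eigenvalues in the normal directions, and to
leading order the equation says that the mean curvature of $\C$ vanishes. The next
order forces the tube to narrow, and it narrows fast enough to have finite volume.
Degeneration along flat subspaces of the same codimension is familiar from the
Pogorelov-type examples of Urbas \cite{Urbas}. The plan of building entire solutions
from barriers modelled on a minimal cone goes back to Bombieri, De Giorgi and Giusti
\cite{BDG}. For Theorem~\ref{thm:class} we slide paraboloids, as in the
Alexandrov--Bakelman--Pucci estimate and in \cite{Savin}, to show that an unbounded
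sublevel set cannot be too thin.

Section~\ref{sec:pre} collects the estimates that we quote. Section~\ref{sec:H}
constructs $H$, Section~\ref{sec:exist} proves Theorem~\ref{thm:main} and
Corollary~\ref{cor:BM}, and Section~\ref{sec:class} proves Theorem~\ref{thm:class}. An
elementary inequality needed in the phase-plane analysis is verified in
Appendix~\ref{app}.

\section{Hessian equations and functions of singular values}\label{sec:pre}

We first recall the standard facts used later. We then record the Hessian of a function
invariant under $O(k)\times O(2)$.

\subsection{Admissible matrices and a priori estimates}

The following properties can be found in \cite{CNS} and \cite[Section~2]{Wang}. The
cone $\Gamma_k$ is a connected component of $\{\sigma_k>0\}$. It is convex, and
$\sigma_k^{1/k}$ is concave on it. If $A\in\Gamma_k$ and $B\ge A$, then
$B\in\Gamma_k$ and $\sigma_k(B)\ge\sigma_k(A)$. Since $n-k+1=k+1$,
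\begin{equation}\label{eq:trace}
 \tr_VA>0\qquad\text{for }A\in\Gamma_k\text{ and every subspace $V$ of dimension }k+1 .
\end{equation}
Let $T(A)=\partial\sigma_k/\partial A$. Its eigenvalues are the values of
$\sigma_{k-1}$ on the lists obtained by omitting one eigenvalue of $A$, and
$\tr T(A)=(k+1)\sigma_{k-1}(A)$. It is nonnegative for $A\in\overline\Gamma_k$.

\begin{lemma}\label{lem:dir}
Let $B$ be a ball, $\varphi\in C^\infty(\partial B)$, and let
$f\in C^\infty(\overline B\times\R)$ be positive and bounded. Then there is an
admissible $u\in C^\infty(\overline B)$ with $F_k[u]=f(x,u)$ in $B$ and $u=\varphi$ on
$\partial B$.
\end{lemma}

For $f=f(x)$ this is the theorem of Caffarelli, Nirenberg and Spruck \cite{CNS}. In
general, solutions of $F_k[u]=f(x,\theta u)$, $0\le\theta\le1$, are uniformly bounded
because $f$ is bounded. The global a priori estimates for right-hand sides depending on
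$u$ (see \cite{Guan} and \cite[Section~3]{Wang}) and the Leray--Schauder theorem then
give a solution.

\begin{lemma}[Chou--Wang \cite{CW}; see also {\cite[Section~4]{Wang}}]\label{lem:CW}
Let $f$ be smooth and positive, and let $u$ be a smooth admissible solution of
$F_k[u]=f(u)$ in $B_R$ with $|u|\le M$.
\begin{enumerate}
\item[\rm(i)] For $R'<R$ we have $|\nabla u|\le C(n,f,M,R,R')$ in $B_{R'}$.
\item[\rm(ii)] Let $w$ be smooth and $k$-convex, and suppose that
$\Omega=\{w>u\}\Subset B_R$. Then $(w-u)^4|D^2u|\le C$ in $\Omega$, where $C$ depends
only on $n$, $f$, $M$, $R$ and the $C^1(\overline\Omega)$ norms of $u$ and $w$.
\end{enumerate}
\end{lemma}

In the critical dimension the Wolff potential is
$\W^\mu(x,R)=\int_0^R\mu(B(x,t))^{1/k}\,dt/t$.

\begin{lemma}\label{lem:pot}
Let $h,w\in C^\infty(\overline B_{2R})$ be admissible.
\begin{enumerate}
\item[\rm(i)] If $F_k[h]$ is constant, then
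$|\nabla h|\le C(n)R^{-n-1}\int_{B_{2R}}|h|$ in $B_{3R/2}$.
\item[\rm(ii)] If $w=0$ on $\partial B_{2R}$, and $\mu$ is the measure $F_k[w]\,dx$ on
$B_{2R}$ extended by zero, then $0\le-w\le C(n)\W^\mu(\cdot,8R)$. If moreover
$\mu(B_{2R})$ is smaller than a dimensional constant, then
$\int_{B_{2R}}e^{-2w}\le C(n)R^n$.
\end{enumerate}
\end{lemma}

Part (i) is \cite[Corollary~3.4]{TW}. The first assertion of (ii) is the global form
\cite[Section~7]{PV} of Labutin's estimate \cite{Lab}. The second follows from it and
the exponential integrability of $\W^\mu/\mu(B_{2R})^{1/k}$, see
\cite[Proposition~5.1]{MZ}.

\subsection{The cone and its invariant functions}

Let $s\ge t\ge0$ be the singular values of the $k\times2$ matrix $x$, and let
$r=|x|=(s^2+t^2)^{1/2}$. Then $t=\dist(x,\C)$ and $s\asymp r$. The function
$s^2t^2=\det(x^Tx)$ is a polynomial, and the set $\{s=t\}$ has codimension two. On
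invariant functions, Lebesgue measure is a constant multiple of
\begin{equation}\label{eq:jac}
 (st)^{k-2}(s^2-t^2)\,ds\,dt .
\end{equation}

Let $E_{ij}$ be the matrix units. Using the action of $O(k)\times O(2)$, we always
compute at $x=sE_{11}+tE_{22}$. The set $\C\setminus\{0\}$ is a connected smooth
submanifold, and its normal space at $sE_{11}$ is
\[
 V=\operatorname{span}\{E_{i2}:\ 2\le i\le k\},\qquad\dim V=k-1 .
\]
Changing the sign of the second column is an isometry that preserves $\C$, fixes
$sE_{11}$ and acts as $-I$ on $V$. Hence the mean curvature vector of $\C$ vanishes.

If $G=G(s,t)$ is $C^2$ and $s>t>0$, the Hessian of $G$ as a function of $x$ is block
diagonal. It consists of the $2\times2$ matrix $D^2_{s,t}G$ in the directions
$E_{11},E_{22}$ and of the eigenvalues
\begin{equation}\label{eq:eig}
 \frac{G_s\pm G_t}{s\pm t}\ \text{ on }E_{12}\mp E_{21},\qquad
 \frac{G_s}{s}\ \text{ on }E_{i1},\qquad
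 \frac{G_t}{t}\ \text{ on }E_{i2}\qquad(3\le i\le k).
\end{equation}

\section{A homogeneous $k$-harmonic function}\label{sec:H}

Throughout this section $k\ge6$. We reduce the equation $F_k[H]=0$ to a first order
ordinary differential equation, trap one of its trajectories between two barriers, and
then extend $H$ across $\C$.

\subsection{Reduction to a first order equation}

Let $H(s,t)>0$ be homogeneous of degree $d>2$, and put
\[
 y=\frac{s-t}{s+t}\in(0,1),\qquad P=\frac{sH_s}{H},\qquad Q=\frac{tH_t}{H},\qquad
 \psi=P-Q .
\]
Then $\psi$ is a function of $y$, and $P=(d+\psi)/2$, $Q=(d-\psi)/2$. We only consider
$0\le\psi<d$. Define
\begin{equation}\label{eq:not}
\begin{gathered}
 a=P\,\frac ts,\qquad b=Q\,\frac st,\qquad \Pi=ab=\frac{d^2-\psi^2}{4},\qquad
 S=a+b=\frac{d(1+y^2)-2y\psi}{1-y^2},\\
 p=\frac{1-y^2}{2y}\,\psi,\qquad q=\frac{1-y^2}{4}\,\psi',\\
 m=(P-1)a+(Q-1)b+2q\,\frac{1+y^2}{1-y^2},\qquad \nu=d(d-1)q-(d-2)\Pi .
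\end{gathered}
\end{equation}
Note that $sP_s=tQ_t=-tP_t=q$. By \eqref{eq:eig}, the matrix $M=stH^{-1}D^2H$ has the
eigenvalues $a$ and $b$, each $k-2$ times, the two eigenvalues
$c_\pm=(Pt\pm Qs)/(s\pm t)$, and the block
\begin{equation}\label{eq:block}
 \begin{pmatrix}\frac ts(P^2-P+q)&PQ-q\\[1mm] PQ-q&\frac st(Q^2-Q+q)\end{pmatrix}.
\end{equation}
One checks that $c_++c_-=p$ and $c_+c_-=\frac12pS-\Pi$. The block has trace $m$ and
determinant $(d-1)(dq-\Pi)=\nu-\Pi$. Therefore
\begin{equation}\label{eq:gen}
 \det(I+\zeta M)=(1+S\zeta+\Pi\zeta^2)^{k-2}
 \bigl(1+p\zeta+(\tfrac12pS-\Pi)\zeta^2\bigr)\bigl(1+m\zeta+(\nu-\Pi)\zeta^2\bigr).
\end{equation}
Let $W_i$ be the coefficient of $\zeta^i$ in the first factor, and set
\[
 D=SW_{k-3}+2\Pi W_{k-4}>0,\qquad \kappa=\frac{2W_{k-3}+SW_{k-4}}{D}>0 .
\]

\begin{lemma}\label{lem:F}
For every value of $q$ we have $\sigma_k(M)=\frac{D}{k-2}\,\F$, where
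\begin{equation}\label{eq:F}
 \F=\frac k2\,pm+\nu\Bigl(1+\frac{k-2}{2}\,p\kappa\Bigr)+\frac12pS-2\Pi .
\end{equation}
Moreover $\kappa\le\Pi^{-1/2}$, and $\kappa\le7/(2S)$ when $k=6$.
\end{lemma}

\begin{proof}
Put $l=k-2$ and $W=1+S\zeta+\Pi\zeta^2$. Since $W(\zeta)=\Pi\zeta^2W(1/(\Pi\zeta))$, we
have $W_{l+i}=\Pi^iW_{l-i}$. The coefficient of $\zeta^2$ in the product of the last
two factors of \eqref{eq:gen} is $\omega=pm+\frac12pS+\nu-2\Pi$. Taking the coefficient
of $\zeta^{l+2}$ in \eqref{eq:gen} and using the symmetry gives
\[
 \sigma_k(M)=\frac p2\Bigl[m(SW_{l-1}+2\Pi W_{l-2})+\nu(2W_{l-1}+SW_{l-2})\Bigr]
 +\omega\,(W_l-\Pi W_{l-2}).
\]
The coefficient of $\zeta^{l-1}$ in the identity $W(W^l)'=lW'W^l$ yields
$l(W_l-\Pi W_{l-2})=D$. Hence $\sigma_k(M)=\frac Dl\F$ with
\begin{equation}\label{eq:F2}
 \F=\frac{k-2}{2}\,p\,(m+\kappa\nu)+\omega,
\end{equation}
which is \eqref{eq:F}.

The polynomial $W^l$ has only negative roots, so the sequence $W_i$ is log-concave. Thus
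$\varrho=W_{l-1}/W_{l-2}\ge(W_{l+1}/W_{l-1})^{1/2}=\sqrt\Pi$. As
$\kappa=(2\varrho+S)/(S\varrho+2\Pi)$, the bound $\kappa\le\Pi^{-1/2}$ is equivalent to
$(S-2\sqrt\Pi)(\varrho-\sqrt\Pi)\ge0$, which is true. For $k=6$ we have
$W_3=4S^3+12S\Pi$ and $W_2=6S^2+4\Pi$, so
\[
 \kappa=\frac{7S(S^2+2\Pi)}{2(S^4+6S^2\Pi+2\Pi^2)}\le\frac7{2S}.\qedhere
\]
\end{proof}

The expression $\F$ is affine in $q$. We write
$\F=\mathcal P(y,\psi)\,q+\mathcal R(y,\psi)$, where
\[
 \mathcal P=\frac{k(1+y^2)}{2y}\,\psi+d(d-1)\Bigl(1+\frac{k-2}2\,p\kappa\Bigr)\ge d(d-1).
\]
The equation $F_k[H]=0$ becomes
\begin{equation}\label{eq:ode}
 \frac{1-y^2}{4}\,\psi'=-\frac{\mathcal R(y,\psi)}{\mathcal P(y,\psi)} .
\end{equation}
The product $S\kappa$ is a smooth function of $\Pi/S^2\ge0$, and $pm$, $pS$ have no
pole at $y=1$. Hence, for $0<\delta<d$, the functions $\mathcal P$ and $\mathcal R$ are
smooth and bounded on $\{0<y\le1,\ 0\le\psi\le\delta y\}$. From \eqref{eq:not} and
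\eqref{eq:F} we obtain
\begin{equation}\label{eq:R}
 \mathcal R(y,0)=-\frac{d^3}4,\qquad
 \mathcal R(1,\psi)=Q\bigl[(k-1)\psi(Q-1)-P^2-Q^2\bigr].
\end{equation}

\subsection{The phase-plane analysis}

The line $\psi=0$, which corresponds to $(st)^{d/2}$, is a lower barrier. The upper
barrier is a line $\psi=\delta y$, which corresponds to
$(st)^{(d-\delta)/2}(s+t)^\delta$.

\begin{lemma}\label{lem:barrier}
For every $k\ge6$ there are $d$ and $\delta$ with $0<\delta<d-2\le C_0n^{-1/2}$ such
that $\F>0$ along $\psi=\delta y$ for all $0<y\le1$. Here $C_0$ is an absolute constant.
\end{lemma}

The proof is given in Appendix~\ref{app}. We fix these values of $d$ and $\delta$.

\begin{lemma}\label{lem:traj}
Equation \eqref{eq:ode} has a smooth solution on $(0,1)$ with $0\le\psi\le\delta y$ and
$q$ bounded. There are $\psi_*\in(0,\delta)$ and $\beta>0$ such that
$|\psi-\psi_*|+|q|\le C(t/s)^\beta$. The numbers $\alpha=(d-\psi_*)/2$ and
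$\gamma=(d-\alpha)/\alpha$ satisfy $\alpha>1$, $\gamma>1$ and
\begin{equation}\label{eq:ind}
 (k-1)(\gamma-1)(\alpha-1)=\alpha(\gamma^2+1).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:R}, the slope prescribed by \eqref{eq:ode} is positive on $\psi=0$. By
Lemma~\ref{lem:barrier} and $\mathcal P>0$, it is less than $\delta$ on
$\psi=\delta y$. So the solution starting at the point $(1/j,0)$ stays between the two
lines up to $y=1$. These solutions have uniformly bounded $q$, and a subsequence
converges as $j\to\infty$ to the required solution on $(0,1)$.

The bracket in \eqref{eq:R} is a concave quadratic polynomial in $\psi$. It is negative
at $0$. It is positive at $\delta$, by Lemma~\ref{lem:barrier} at $y=1$, where $q=0$ on
the barrier. Hence it has a single zero $\psi_*$ in $[0,\delta]$, and
$\mathcal R(1,\psi)/(\psi-\psi_*)$ has a positive lower bound on $[0,\delta]$. In the
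variable $\vartheta=\log(s/t)=\log\frac{1+y}{1-y}$, the equation reads
\[
 \frac{d\psi}{d\vartheta}=2q=-\frac{2\mathcal R(1,\psi)}{\mathcal P(1,\psi)}
 +O(e^{-\vartheta})\qquad\text{for }\vartheta\ge1 .
\]
It follows that $\psi-\psi_*$ and $q$ decay exponentially in $\vartheta$. We have
$\alpha>(d-\delta)/2>1$, and $\gamma>1$ because $\psi_*>0$. Finally, \eqref{eq:ind} is
the equation $\mathcal R(1,\psi_*)=0$ with $Q=\alpha$ and $P=\gamma\alpha$.
\end{proof}

We now define $H=0$ on $\C$, and elsewhere
\[
 H=s^d\exp\Bigl(-\int_0^{\log(s/t)}Q\,d\vartheta\Bigr).
\]
Then $tH_t/H=Q$ and $sH_s/H=P$. By Lemma~\ref{lem:traj},
\begin{equation}\label{eq:size}
 H\asymp t^\alpha s^{d-\alpha}=(ts^\gamma)^\alpha .
\end{equation}
Identity \eqref{eq:ind} gives $(k-1)(\gamma-1)>\gamma^2+1>2$. Since
$d=\alpha(1+\gamma)$, we conclude that
\begin{equation}\label{eq:gamma}
 (k-1)\gamma>k+1,\qquad (k-1)(d-2)>2 .
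\end{equation}

\begin{remark}\label{rem:12}
The inequality $(k-1)(\gamma-1)>\gamma^2+1$ has a real solution only if $(k-1)^2>4k$.
For integers $k\ge2$ this means $k\ge6$. So a function with these asymptotics along
$\C$ cannot exist when $n\le10$.
\end{remark}

\subsection{Admissibility and extension across the cone}

Let $\mathcal K$ be the closure of the set of pairs
\[
 (A,e)=\Bigl(\frac{t^2}{H}D^2H(x),\ \frac{x}{|x|}\Bigr),\qquad s>t>0 .
\]
The strict inequality in the next lemma will allow us to perturb $H$ by a function that
decays at infinity.

\begin{lemma}\label{lem:K}
The set $\mathcal K$ is compact. Every $(A,e)\in\mathcal K$ satisfies
\[
 A\in\overline\Gamma_k\cap\Gamma_{k-1},\qquad\sigma_k(A)=0,\qquad
 \tr T(A)>2\,T(A)e\cdot e .
\]
\end{lemma}

\begin{proof}
We have $A=(t/s)M$. Since $P,Q,p,q,c_+$ and $c_-=p-c_+$ are bounded, so is $A$. By
construction $\sigma_k(A)=0$. As $y\to1$, \eqref{eq:block} and Lemma~\ref{lem:traj}
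show that $A$ converges to a matrix with eigenvalues $\alpha(\alpha-1)$ once, $\alpha$
with multiplicity $k-2$, and $0$ otherwise. This limit lies in $\Gamma_{k-1}$.

Increasing $q$ adds to $M$ a positive multiple of $\xi\otimes\xi$, where
$\xi=(tE_{11}-sE_{22})/r$. Since $\mathcal P>0$, Lemma~\ref{lem:F} gives
$\sigma_k(A+\lambda\xi\otimes\xi)>0$ for all $y\in(0,1)$ and $\lambda>0$. For $y$ near
$1$ these matrices lie in $\Gamma_{k-1}$, hence in $\Gamma_k$. By connectedness all of
them lie in $\Gamma_k$. Thus $A\in\overline\Gamma_k$.

For $y\le y_0<1$, the derivative $\partial_q\sigma_k(M)=D\mathcal P/(k-2)$ has a positive
lower bound. So do $T(A)\xi\cdot\xi$ and therefore $\sigma_{k-1}(A)$. Together with the
limit at $y=1$, this shows that $\sigma_{k-1}(A)>0$ on $\mathcal K$. By Maclaurin's
inequalities, $A\in\Gamma_{k-1}$.

For the last assertion, let $\sigma'_j$ be the elementary symmetric functions of the
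$2k-1$ eigenvalues left after omitting $\lambda_i$. Choose $i$ so that
$\sigma'_{k-1}>0$ is the largest eigenvalue of $T(A)$. From $\sigma_k(A)=0$ we get
$\lambda_i=-\sigma'_k/\sigma'_{k-1}$. Newton's inequality
$\sigma_k'\sigma'_{k-2}\le\frac{k-1}{k+1}(\sigma'_{k-1})^2$ gives
\[
 \tr T(A)=(k+1)\Bigl(\sigma'_{k-1}-\frac{\sigma'_k\sigma'_{k-2}}{\sigma'_{k-1}}\Bigr)
 \ge2\sigma'_{k-1}\ge2\,T(A)e\cdot e .
\]
If equality holds throughout, the remaining eigenvalues all equal some $c>0$, we have
$\lambda_i=-c$, and $e$ is an eigenvector for $\lambda_i$. Then $Ae\cdot e<0$. But
homogeneity gives $Ae\cdot e=d(d-1)t^2/r^2$, so $Ae\cdot e\ge0$ on $\mathcal K$.
\end{proof}

We have $|\nabla H|\le CH/t$ and $|D^2H|\le CH/t^2$ on $\{s>t>0\}$. The complement of
this set has codimension two, and $\C$ has codimension $k-1$. Since $\alpha>1$, it
follows that
\[
 H\in C^1(\R^n)\cap W^{2,1}_{\rm loc}(\R^n)\cap W^{2,\infty}_{\rm loc}(\R^n\setminus\C),
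 \qquad \nabla H=0\text{ on }\C .
\]
By convexity of $\overline\Gamma_k$, the mollifications of $H$ are $k$-convex. Hence so
is $H$.

\begin{lemma}\label{lem:super}
Let $K>0$ and $\eta\in C_c^\infty(\R^n\setminus\C)$. Let $v$ be admissible in an open
set, and suppose that $\sigma_k(D^2(KH-\eta))\le\frac12F_k[v]$ almost everywhere in it.
Then $v-(KH-\eta)$ has no local maximum.
\end{lemma}

\begin{proof}
Suppose there is one at $x_0$. If $x_0\notin\C$, Bony's maximum principle \cite{Bony}
gives points $x_i\to x_0$, outside any prescribed null set, at which $D^2(KH-\eta)$
converges to a matrix $B\ge D^2v(x_0)$. Then
$F_k[v](x_0)\le\sigma_k(B)\le\frac12F_k[v](x_0)$, which is impossible.

If $x_0\in\C\setminus\{0\}$, then $\nabla v(x_0)=0$, and $v|_\C$ has a local maximum at
$x_0$. So $D^2v(x_0)\le0$ on the tangent space of $\C$, contrary to \eqref{eq:trace}.
If $x_0=0$, then $D^2v(0)\le0$ because $d>2$, which is again impossible.
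\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:H}]
Lemma~\ref{lem:super} with $\eta=0$ shows that $H$ is $k$-harmonic. The two-sided bound
is \eqref{eq:size}, and the bound on $d$ comes from Lemma~\ref{lem:barrier}. On
$\{H<1\}$ we have $t\le Cs^{-\gamma}$. By \eqref{eq:jac} and \eqref{eq:gamma},
\[
 |\{H<1\}|\le C+C\int_1^\infty s^{k-(k-1)\gamma}\,ds<\infty .\qedhere
\]
\end{proof}

\section{Solutions asymptotic to the homogeneous function}\label{sec:exist}

The function $H$ is an upper barrier for \eqref{eq:L}. We now construct a lower barrier
asymptotic to $H$ and find a smooth solution between the two.

\subsection{A subsolution}

There is no nonconstant bounded $k$-convex function on $\R^{2k}$, so one cannot simply
add a small $k$-convex function to $H$. We use Lemma~\ref{lem:K} instead, together with
a separate barrier in a thin tube around $\C$.

\begin{proposition}\label{prop:sub}
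There are $\tau,c_0>0$ and a continuous function $\underline u$ on $\R^n$ such that
\[
 H-(1+|x|^2)^{-\tau/2}\le\underline u\le H,
\]
and $F_k[\varphi](x_0)\ge c_0$ whenever a $C^2$ function $\varphi$ touches
$\underline u$ from above at $x_0$.
\end{proposition}

\begin{proof}
\textbf{Step 1: the two barriers.}
Let $\rho=(1+r^2)^{-\tau/2}$ with $0<\tau\le1$, and let $e=x/r$. Then
\[
 -D^2\rho=\frac{\tau\rho}{1+r^2}\,J,\qquad
 J=I-(2+\tau)\frac{r^2}{1+r^2}\,e\otimes e .
\]
Note that $I-(2+\tau)e\otimes e\le J\le I$, and that $J\ge\frac25I$ for $r\le\frac12$.
By Lemma~\ref{lem:K} and compactness, we can fix $\tau$ so small that
$\tr(T(A)J)\ge c>0$ for all $(A,e)\in\mathcal K$. Since $A$ ranges over a compact subset
of $\Gamma_{k-1}$ on which $\sigma_k=0$, there is then $\theta_0>0$ such that
\begin{equation}\label{eq:pert}
 A+\theta J\in\Gamma_k,\qquad\sigma_k(A+\theta J)\ge c\,\theta
 \qquad\text{for }0<\theta\le\theta_0 .
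\end{equation}
By \eqref{eq:gamma} we may also assume
\begin{equation}\label{eq:tau}
 (k-1)\min\{2\gamma-\tau,\ d-2\}\ge2+\tau .
\end{equation}

We shall choose a large $L$, then a large $N$, and then a small $\varepsilon$. The
constants $c$ and $C$ do not depend on $N$ or $\varepsilon$, whereas $c'>0$ may. Put
\[
 \ell=(\varepsilon\rho)^{1/\alpha}r^{-\gamma},\qquad
 Y=\frac{st}{r\ell}\asymp\frac t\ell .
\]
By \eqref{eq:size}, $H\asymp\varepsilon\rho Y^\alpha$. For $r\ge\frac14$ we have
$\ell\le C\varepsilon^{1/\alpha}$. Fix $L$ so that $H\ge3\varepsilon\rho$ whenever
$Y\ge L$. Choose a smooth function $\chi(r)$ with $-2\le\chi\le1$, equal to $-2$ for
$r\le\frac13$ and to $1$ for $r\ge\frac12$. Define
\[
 u_1=H-N\varepsilon\rho\quad\text{in }\R^n,\qquad
 u_2=\varepsilon\rho\Bigl(\frac{Y^2}{L^2}+\chi-N\Bigr)\quad\text{in }
 \mathcal T=\{Y<L,\ r>\tfrac14\}.
\]
The function $u_2$ is smooth, and $u_2<u_1$ on $\partial\mathcal T$. Hence
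\[
 \underline u=\max\{u_1,u_2\}\ \text{ in }\mathcal T,\qquad
 \underline u=u_1\ \text{ outside }\mathcal T
\]
is continuous. It satisfies $H-\rho\le\underline u\le H$ if $N\ge2$ and
$N\varepsilon\le1$. Points with $r\ge\frac12$ and $H<\varepsilon\rho$ lie in
$\mathcal T$, and $u_2>u_1$ there. So it suffices to prove the differential inequality
for $u_1$ on $\{r\le\frac12\}\cup\{H\ge\varepsilon\rho\}$ and for $u_2$ on $\mathcal T$.

\medskip\noindent\textbf{Step 2: the outer barrier.}
For $r\le\frac12$, $u_1$ is the sum of the $k$-convex function $H$ and a smooth
function with Hessian at least $c'I$. The inequality follows at these points.

Consider the open set $\{r>\frac14,\ H>\varepsilon\rho/2\}$, which does not meet $\C$.
There $c\le Y\le r/\ell$, and almost everywhere
\[
 D^2u_1=\frac H{t^2}\,(A+\theta J),\qquad
 \theta=\frac{N\varepsilon\tau\rho\,t^2}{(1+r^2)H}
 \le CN\frac{\ell^2}{r^2}\,Y^{2-\alpha}\le CN\frac\ell r .
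\]
In the last step we used $\alpha>1$. Thus $\theta\le\theta_0$ when $\varepsilon$ is
small. Since $H/t^2\asymp\varepsilon\rho\,\ell^{-2}Y^{\alpha-2}$, evaluation at the two
ends of the range of $Y$ gives
\[
 H/t^2\ge c\min\{\varepsilon\rho\,\ell^{-2},\ r^{d-2}\}
 \ge c'\min\{r^{2\gamma-\tau},\ r^{d-2}\}.
\]
By \eqref{eq:pert} and \eqref{eq:tau}, almost everywhere $D^2u_1\in\Gamma_k$ and
\[
 F_k[u_1]\ge c\,(H/t^2)^k\,\theta\ge c'(H/t^2)^{k-1}r^{-2-\tau}\ge c' .
\]
The set $\{B\in\Gamma_k:\sigma_k(B)\ge c'\}$ is closed and convex. So the
mollifications of $u_1$ satisfy the same inequality, and in the limit it holds for
test functions touching $u_1$ from above.

\medskip\noindent\textbf{Step 3: the inner barrier.}
Put $\Lambda=\varepsilon\rho/(L\ell)^2$. Then $u_2=G+\varepsilon\rho(\chi-N)$ with
$G=\Lambda r^{-2}s^2t^2$. The radial function $\Lambda$ satisfies
$r|\Lambda'|+r^2|\Lambda''|\le C\Lambda$. In $\mathcal T$ we have $t\le CL\ell$, so
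$\varsigma=t/r$ is small when $\varepsilon$ is small. Direct differentiation gives
\[
 G_{tt},\ \frac{G_t}{t}=2\Lambda\bigl(1+O(\varsigma^2)\bigr),\qquad
 G_{st}=O(\Lambda\varsigma),\qquad
 G_{ss},\ \frac{G_s}{s}=O(\Lambda\varsigma^2).
\]
The two eigenvalues $(G_s\pm G_t)/(s\pm t)$ are $O(\Lambda\varsigma)$. Their sum is
$2(sG_s-tG_t)/(s^2-t^2)=O(\Lambda\varsigma^2)$; this cancellation expresses the
minimality of $\C$. Let $\pi_V$ be the orthogonal projection onto $V$. By \eqref{eq:eig},
\[
 D^2u_2=\Lambda\bigl(2\pi_V+E+\theta(J+O(N^{-1}))\bigr),\qquad
 |E|\le C\varsigma,\qquad|\tr_{V^\perp}E|\le C\varsigma^2,
\]
where now $\theta=N\tau L^2\ell^2/(1+r^2)$. Observe that $\varsigma^2\le C\theta/N$ and
$\tr_{V^\perp}J\ge k-1-\tau\ge1$. For a small symmetric matrix $B$,
\[
 \sigma_k(2\pi_V+B)=2^{k-1}\tr_{V^\perp}B+O(|B|^2).
\]
Consequently
\[
 \Lambda^{-k}F_k[u_2]\ge\theta\bigl(2^{k-1}-CN^{-1}-C\theta\bigr)\ge\theta ,
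\]
provided that $N$ is large and then $\varepsilon$ is small. Since
$2\pi_V\in\Gamma_{k-1}$, we also have $D^2u_2\in\Gamma_k$. Finally
$\Lambda\ge c'r^{2\gamma-\tau}$, so \eqref{eq:tau} gives
$F_k[u_2]\ge c'\Lambda^{k-1}r^{-2-\tau}\ge c'$.
\end{proof}

\subsection{Existence and regularity}

The construction does not depend on the particular right-hand side.

\begin{theorem}\label{thm:gen}
Let $n=2k\ge12$, and let $f\in C^\infty(\R)$ be positive and bounded on $[-2,\infty)$.
For every sufficiently large $K$ there is an admissible $u\in C^\infty(\R^n)$ with
\[
 F_k[u]=f(u),\qquad KH-1\le u<KH,\qquad\lim_{|x|\to\infty}(u-KH)=0 .
\]
\end{theorem}

For $k\ge3$ there is no purely interior second derivative estimate \cite{Urbas}. To
apply Lemma~\ref{lem:CW}(ii), we must therefore show that the solution does not touch
its upper barrier.

\begin{proof}
\textbf{Step 1: approximation.}
Changing $f$ on $(-\infty,-2)$, we may assume that $f$ is bounded. Let
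$\underline u_K(x)=\underline u(K^{1/d}x)$. Then $KH-1\le\underline u_K\le KH$, and
$KH-\underline u_K\to0$ at infinity. Test functions touching $\underline u_K$ from
above satisfy $F_k\ge c_0K^{n/d}$. We take $K$ so large that $c_0K^{n/d}>\sup f$.

By Lemma~\ref{lem:dir} there are smooth admissible solutions $u_j$ of
$F_k[u_j]=f(u_j)$ in $B_j$ with $|u_j-KH|\le1/j$ on $\partial B_j$. The function
$\underline u_K-u_j$ has no interior maximum, by the choice of $K$. Neither has
$u_j-KH$, by Lemma~\ref{lem:super}. Therefore
\begin{equation}\label{eq:sandwich}
 \underline u_K-1/j\le u_j\le KH+1/j\qquad\text{in }B_j .
\end{equation}
By Lemma~\ref{lem:CW}(i), a subsequence converges locally uniformly to a function $u$
with $\underline u_K\le u\le KH$. On each fixed ball, $F_k[u_j]$ has a positive lower
bound independent of $j$.

\medskip\noindent\textbf{Step 2: strict separation.}
Let $x_0\notin\C$, and choose $\eta\in C_c^\infty(\R^n\setminus\C)$ with $\eta(x_0)>0$.
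On the support of $\eta$ the matrix $D^2H$ is bounded, and $\sigma_k(D^2H)=0$. So after
multiplying $\eta$ by a small constant, Lemma~\ref{lem:super} applies to $u_j$ for all
large $j$. It gives $u_j\le KH-\eta+1/j$, and hence $u(x_0)<KH(x_0)$.

Next we treat the origin. Choose $b>0$ with $F_k[b|x|^2]<F_k[u_j]$ in $B_1$ for all
$j$. For $R<1$, comparison in $B_R$ and \eqref{eq:sandwich} give
$u(0)\le CR^d-bR^2$. This is negative for small $R$, because $d>2$.

Finally, $\C\setminus\{0\}$ is minimal of dimension $k+1$. By \eqref{eq:trace}, the
restriction of $u_j$ to it is subharmonic, and so is the restriction of $u$. The latter
is nonpositive, and it is negative near the origin. As $\C\setminus\{0\}$ is connected,
the strong maximum principle gives $u<0=KH$ on $\C$. Thus $u<KH$ everywhere.

\medskip\noindent\textbf{Step 3: regularity.}
Fix $R$, and choose $b>0$ with $KH-u\ge4b$ on $B_R$. Choose $R'>R$ with
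$KH-\underline u_K<b/2$ on $\partial B_{R'}$. Let $\widetilde H$ be a mollification of
$KH$ with $|\widetilde H-KH|\le b$ on $\overline B_{R'}$, and put $w=\widetilde H-2b$.
For large $j$ we have $w<u_j$ on $\partial B_{R'}$ by \eqref{eq:sandwich}, while
$w-u_j\ge b/2$ on $B_R$. Lemma~\ref{lem:CW} now bounds $D^2u_j$ on $B_R$ independently
of $j$. The equation is then uniformly elliptic there. The Evans--Krylov and Schauder
estimates show that $u$ is a smooth admissible solution in $B_R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:gen} with $f(z)=e^{-z}$. Then
$e^{-KH}\le e^{-u_K}\le e^{1-KH}$. By homogeneity,
\[
 \int_{\R^n}e^{-KH}\,dx=K^{-n/d}\,|\{H<1\}|\int_0^\infty z^{n/d}e^{-z}\,dz ,
\]
which is finite by Theorem~\ref{thm:H}. Since $u_K<0$ on the unbounded set $\C$, the
function $u_K$ is not a bubble.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:BM}]
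The function $u_K(Kx)-n\log K$ solves \eqref{eq:L} and has the same mass as $u_K$. It
differs from $K^{1+d}H(x)-n\log K$ by at most $1$. Let $K\to\infty$.
\end{proof}

\begin{remark}
With $f\equiv1$, Theorem~\ref{thm:gen} gives smooth entire solutions of $F_k[u]=1$ that
are bounded from below and are not quadratic. Non-quadratic entire solutions of this
equation were first found by Warren \cite{Warren}. Ours show that the quadratic lower
bound in the Liouville theorem of Hu and Jiao \cite{HJ} cannot be replaced by a
constant lower bound.
\end{remark}

\section{Classification under a growth condition}\label{sec:class}

In this section $k\ge2$. We show that a solution violating \eqref{eq:proper} has a
sublevel set that is at least $(k+1)$-dimensional on large scales. The growth condition
gives this set a definite thickness, and the resulting volume is incompatible with
finite mass.

\subsection{A covering estimate for contact sets}

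\begin{lemma}\label{lem:cover}
Let $0<\theta\le\frac18$. Suppose that $g\in C^2(\overline B_1)$ satisfies
$F_k[g]\le1$, $g\ge-\frac1{16}$ and $g(0)\le\theta^2/2$. Then, for $0<\rho\le\frac14$,
the $\rho$-neighborhood of $\{g\le\theta^2\}\cap\overline B_{3/4}$ has measure at least
$c(n)\theta^n\rho^{k-1}$.
\end{lemma}

\begin{proof}
Let $Z$ be the set of points at which $g(x)+\frac12|x-y|^2$ attains its minimum over
$\overline B_1$ for some $y\in\overline B_\theta$. The minimum is at most $\theta^2$.
Hence $Z$ is a compact subset of $\{g\le\theta^2\}\cap\overline B_{3/4}$. Put
$\varphi=g+\frac12|x|^2$. At each point of $Z$ the graph of $\varphi$ has a supporting
plane over $\overline B_1$. Thus $D^2\varphi\ge0$ on $Z$, the map $\nabla\varphi$ is
monotone on $Z$, and $\nabla\varphi(Z)=\overline B_\theta$.

On $Z$, the $k$-th largest eigenvalue of $D^2g$ is less than a constant $\Lambda(n)$.
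Otherwise, in suitable coordinates, $D^2g\ge\operatorname{diag}(\Lambda I_k,-I_k)$. For
large $\Lambda$ this matrix lies in $\Gamma_k$ and has $\sigma_k>1$, contrary to
$F_k[g]\le1$. So all but $k-1$ eigenvalues of $D^2\varphi$ are bounded on $Z$, and
\[
 \det D^2\varphi\le C\rho^{-(k-1)}\det(I+\rho D^2\varphi)\qquad\text{on }Z .
\]
The map $x\mapsto x+\rho\nabla\varphi(x)$ is injective on $Z$, and it sends
$Z\cap B(z,\rho)$ into $B(z,2\rho)$. Applying the area formula twice, we find
\[
 |\nabla\varphi(Z\cap B(z,\rho))|
 \le C\rho^{-(k-1)}\int_{Z\cap B(z,\rho)}\det(I+\rho D^2\varphi)\,dx\le C\rho^{k+1}.
\]
A maximal $\rho$-separated subset of $Z$ therefore has at least
$c\,\theta^n\rho^{-k-1}$ points. The balls of radius $\rho/2$ about these points are
disjoint, and the lemma follows.
\end{proof}

\subsection{Completion of the classification}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
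We may assume $d\ge2$. By \cite[Theorem~1.8]{DFGQ}, it is enough to prove
\eqref{eq:proper}. Suppose instead that $u(x_j)\le C$ along a sequence
$|x_j|\to\infty$. Put $R=|x_j|/4$, and translate so that $x_j$ is the origin. Then
\[
 u(0)\le C,\qquad u\le CR^d\ \text{ in }B_{2R},\qquad
 \mathfrak m:=\int_{B_{2R}}e^{-u}\,dx\to0 .
\]
All constants below are independent of $j$, and $j$ is large.

\medskip\noindent\textbf{Step 1: an almost $k$-harmonic majorant.}
Choose $\varepsilon>0$ smaller than both $R^{-n}$ and the minimum of $e^{-u}$ on
$\overline B_{2R}$. By Lemma~\ref{lem:dir} there are smooth admissible functions $h$
and $w$ with
\[
 F_k[h]=\varepsilon,\quad F_k[w]=e^{-u}\quad\text{in }B_{2R},\qquad
 h=u,\quad w=0\quad\text{on }\partial B_{2R}.
\]
Since $F_k[h+w]\ge F_k[w]$, the comparison principle gives
\[
 h+w\le u\le h\le CR^d .
\]
Also $h\ge u\ge-e^{-u}$, so $\int_{B_{2R}}|h|\le CR^{n+d}$. By Lemma~\ref{lem:pot}(i),
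\begin{equation}\label{eq:lip}
 |\nabla h|\le CR^{d-1}\qquad\text{in }B_{3R/2}.
\end{equation}
For $x\in B_R$, integration over $B(x,R^{1-d})$ gives
$cR^{n(1-d)}e^{-h(x)}\le\mathfrak m$. Hence
\begin{equation}\label{eq:low}
 h\ge-C_1\log R\qquad\text{in }B_R .
\end{equation}

\medskip\noindent\textbf{Step 2: the value at the center.}
Let $\mu$ be the restriction of $e^{-u}dx$ to $B_{2R}$. By \eqref{eq:low} and
Lemma~\ref{lem:pot}(ii),
\[
 \int_{B_R}e^{-2u}\le\int_{B_R}e^{-2h}e^{-2w}\le R^{C}.
\]
The Cauchy--Schwarz inequality then gives $\mu(B_\rho)^{1/k}\le R^{C_2}\rho$ for
$\rho\le R$. We use this bound for $\rho\le R^{-C_2}$, and the bound
$\mu(B_\rho)\le\mathfrak m$ for larger $\rho$. This yields
\[
 -w(0)\le C\,\W^\mu(0,8R)\le C+C\,\mathfrak m^{1/k}\log R .
\]
Therefore $h(0)\le u(0)-w(0)\le o(\log R)$.

\medskip\noindent\textbf{Step 3: the volume of a sublevel set.}
The hypothesis on $d$ means that $n-d(k-1)>0$. Fix $\theta\in(0,\frac18]$ with
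$16C_1\theta^2<n-d(k-1)$, and put
\[
 g(x)=\frac{h(Rx)}{16C_1\log R}.
\]
By \eqref{eq:low}, Step~2 and the choice of $\varepsilon$, Lemma~\ref{lem:cover} applies
to $g$. We take $\rho=R^{-d}$ and return to the original scale. By \eqref{eq:lip}, we
obtain a subset of $B_R$ of measure at least $c\,\theta^nR^{n-d(k-1)}$ on which
$h\le16C_1\theta^2\log R+C$. Consequently
\[
 \mathfrak m\ge\int_{B_R}e^{-h}\,dx\ge c\,\theta^nR^{\,n-d(k-1)-16C_1\theta^2}\to\infty ,
\]
which contradicts $\mathfrak m\to0$.
\end{proof}

\appendix
\section{Verification of the barrier inequality}\label{app}

We prove Lemma~\ref{lem:barrier}. Put $z=y^2\in[0,1]$. Along $\psi=\delta y$, the
quantities in \eqref{eq:not} are
\begin{gather*}
 p=2q=\frac\delta2(1-z),\qquad\Pi=\frac{d^2-\delta^2z}4,\qquad
 (1-z)S=d(1+z)-2\delta z,\\
 (1-z)m=\frac12(d^2+\delta^2z)(1+z)-2(d-1)\delta z-d(1+z)+\frac\delta2(1-z^2),\\
 4\nu=d(d-1)\delta(1-z)-(d-2)(d^2-\delta^2z).
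\end{gather*}
In the two regimes below $\nu$ is negative. So replacing $\kappa$ by an upper bound
from Lemma~\ref{lem:F} gives a lower bound for $\F$.

\medskip\noindent\textbf{Large $k$.}
Let $d=2+\eta$ and $\delta=\eta/2$, with $\eta>0$ small. With absolute constants in the
error terms,
\[
 (1-z)m=\frac\eta4(5-z^2)+O(\eta^2),\qquad
 \nu=-\frac\eta4(3+z)+O(\eta^2),\qquad\kappa\le1+O(\eta),
\]
and the term $\omega$ in \eqref{eq:F2} is bounded. Hence
$(1-z)(m+\kappa\nu)\ge\frac\eta2(1+z)-C\eta^2$, and
\[
 \F\ge\frac{(k-2)\eta}{8}\Bigl(\frac\eta2-C\eta^2\Bigr)-C .
\]
This is positive for $\eta=C'k^{-1/2}$, if the absolute constant $C'$ is large and $k$
is large.

\medskip\noindent\textbf{Arbitrary $k\ge6$.}
Only finitely many values of $k$ remain. It is therefore enough to find some pair
$(d,\delta)$ for each of them and to enlarge $C_0$. Let $\delta=cd$ with
$0<c\le\frac12$ fixed, and let $d\to\infty$. If $\widehat\kappa$ is an upper bound for
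$d\kappa$, then $8\F/d^3\ge\Phi(z,c)+O(1/d)$ uniformly in $z$, where
\[
 \Phi(z,c)=kc\bigl[(1+c^2z)(1+z)-4cz\bigr]
 -2(1-c)(1+cz)\Bigl(1+\frac{(k-2)c}{4}(1-z)\,\widehat\kappa\Bigr).
\]
It remains to make $\Phi$ positive on $0\le z\le1$.

For $k\ge7$ take $c=\frac12$. Since $d\kappa\le d\,\Pi^{-1/2}\le4/\sqrt3<7/3$, we may
use $\widehat\kappa=7/3$. Then
\[
 48\,\Phi(z,\tfrac12)=(50-115z+77z^2)+(k-7)(10-11z+13z^2)>0,
\]
because both quadratic polynomials have negative discriminant.

For $k=6$ we use
$\widehat\kappa=\dfrac{7d}{2S}=\dfrac{7(1-z)}{2(1+z-2cz)}$. Then $\Phi$ is smooth near
$[0,1]\times\{\frac12\}$, and
\[
 8\,\Phi(z,\tfrac12)=(1-z)(2+z+7z^2),\qquad
 \Phi(1,c)=2(1-c)(1-2c)(3c-1).
\]
The first formula shows that $\partial_z\Phi<0$ near $(1,\frac12)$. Take $c$ slightly
smaller than $\frac12$. For $z$ in a fixed neighborhood of $1$ we get
$\Phi(z,c)\ge\Phi(1,c)>0$. For the remaining $z$, positivity follows from the first
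formula by continuity. This completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{BDG} E.~Bombieri, E.~De Giorgi and E.~Giusti, Minimal cones and the Bernstein
problem, \emph{Invent. Math.} 7 (1969), 243--268.

\bibitem{Bony} J.-M.~Bony, Principe du maximum dans les espaces de Sobolev,
\emph{C. R. Acad. Sci. Paris S\'er. A} 265 (1967), 333--336.

\bibitem{BM} H.~Brezis and F.~Merle, Uniform estimates and blow-up behavior for
solutions of $-\Delta u=V(x)e^u$ in two dimensions, \emph{Comm. Partial Differential
Equations} 16 (1991), 1223--1253.

\bibitem{CNS} L.~Caffarelli, L.~Nirenberg and J.~Spruck, The Dirichlet problem for
nonlinear second order elliptic equations, III, \emph{Acta Math.} 155 (1985), 261--301.

\bibitem{CC} S.-Y.~A.~Chang and W.~Chen, A note on a class of higher order conformally
covariant equations, \emph{Discrete Contin. Dynam. Systems} 7 (2001), 275--281.

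\bibitem{CL} W.~Chen and C.~Li, Classification of solutions of some nonlinear elliptic
equations, \emph{Duke Math. J.} 63 (1991), 615--622.

\bibitem{ChouWan} K.-S.~Chou and T.~Y.-H.~Wan, Asymptotic radial symmetry for solutions
of $\Delta u+e^u=0$ in a punctured disc, \emph{Pacific J. Math.} 163 (1994), 269--276.

\bibitem{CW} K.-S.~Chou and X.-J.~Wang, A variational theory of the Hessian equation,
\emph{Comm. Pure Appl. Math.} 54 (2001), 1029--1064.

\bibitem{DFGQ} W.~Dai, J.~Fu, C.~Gui and G.~Qin, Optimal rigidity results for the
$k$-Hessian equation of Lane--Emden type, arXiv:2608.04422.

\bibitem{Esp} P.~Esposito, A classification result for the quasi-linear Liouville
equation, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 35 (2018), 781--801.

\bibitem{Guan} B.~Guan, The Dirichlet problem for a class of fully nonlinear elliptic
equations, \emph{Comm. Partial Differential Equations} 19 (1994), 399--416.

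\bibitem{HJ} J.~Hu and H.~Jiao, A Liouville theorem for the real $k$-Hessian equation
with a one-sided growth condition, arXiv:2610.35565.

\bibitem{KL} M.~Kerckhove and G.~Lawlor, A family of stratified area-minimizing cones,
\emph{Duke Math. J.} 96 (1999), 401--424.

\bibitem{Lab} D.~A.~Labutin, Potential estimates for a class of fully nonlinear
elliptic equations, \emph{Duke Math. J.} 111 (2002), 1--49.

\bibitem{LS} Y.~Y.~Li and I.~Shafrir, Blow-up analysis for solutions of
$-\Delta u=Ve^u$ in dimension two, \emph{Indiana Univ. Math. J.} 43 (1994), 1255--1270.

\bibitem{MZ} S.~Ma and S.~Zang, Isolated singularities of $k$-Hessian equations,
arXiv:2610.29079.

\bibitem{PV} N.~C.~Phuc and I.~E.~Verbitsky, Quasilinear and Hessian equations of
Lane--Emden type, \emph{Ann. of Math.} 168 (2008), 859--914.

\bibitem{Savin} O.~Savin, Small perturbation solutions for elliptic equations,
\emph{Comm. Partial Differential Equations} 32 (2007), 557--578.

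\bibitem{TW} N.~S.~Trudinger and X.-J.~Wang, Hessian measures II, \emph{Ann. of Math.}
150 (1999), 579--604.

\bibitem{Urbas} J.~Urbas, On the existence of nonclassical solutions for two classes of
fully nonlinear elliptic equations, \emph{Indiana Univ. Math. J.} 39 (1990), 355--382.

\bibitem{Wang} X.-J.~Wang, The $k$-Hessian equation, in \emph{Geometric Analysis and
PDEs}, Lecture Notes in Math. 1977, Springer, 2009, 177--252.

\bibitem{Warren} M.~Warren, Nonpolynomial entire solutions to $\sigma_k$ equations,
\emph{Comm. Partial Differential Equations} 41 (2016), 848--853.

\end{thebibliography}
\end{document}
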